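\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oH}{\overline H}
\newcommand{\uH}{\underline H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetry of minimizers up to dimension seven]
{Symmetry of minimizers of semilinear elliptic problems
up to dimension seven, for every nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded solutions of $-\Delta u=f(u)$ in $\R^n$, where $f$ is an
arbitrary $C^1$ function. We prove that minimizers of the energy depend on
only one variable when $n\le7$, and that so do monotone solutions with
constant limits when $n\le8$. The second statement is De Giorgi's conjecture,
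under the usual limit assumption, for every nonlinearity. Both ranges of
dimensions are optimal. For arbitrary $f$ these results were known for
$n\le3$. Savin's theorem reaches the optimal dimensions, but it requires a
double-well potential with nondegenerate wells. Our proof rests on an
improvement of flatness, valid in all dimensions, which needs no information
on the potential near its minima. The corresponding question for stable
solutions and arbitrary $f$ is left open.
\end{abstract}

\maketitle

\section{Introduction and results}

Fix a function $f\in C^1(\R)$ with primitive $F$, and let $n\ge2$. We are
concerned with bounded solutions $u\in C^2(\R^n)$ of
\begin{equation}\label{problem}
-\Delta u=f(u)\qquad\text{in }\R^n .
\end{equation}
Given such a solution, we put
$$
a=\inf u,\qquad b=\sup u,\qquad W=\max_{[a,b]}F-F .
$$
Thus $W\ge0$ on $[a,b]$, and \eqref{problem} is the Euler--Lagrange equation of
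$$
E(v;U)=\int_U\frac12|\nabla v|^2+W(v)\ dx .
$$

We call $u$ a {\it minimizer} if $E(u;B)\le E(v;B)$ for every ball $B$ and
every $v\in u+H^1_0(B)$ with $a\le v\le b$. Because of the restriction on the
values of $v$, this is a weaker requirement than minimality under all
compactly supported perturbations. We call $u$ {\it one-dimensional} if it is
a function of $x\cdot e$ for some unit vector $e$; constants are included.
Finally, a nonconstant solution is {\it flat at infinity} if there are a unit
vector $e$ and a sequence $R_k\to\infty$ such that
\begin{equation}\label{flatinf}
u(R_kx)\longrightarrow a+(b-a)\chi_{\{x\cdot e>0\}}
\qquad\text{in }L^1_{\rm loc}(\R^n).
\end{equation}

A central aim in the study of minimizers and stable solutions is to find the
properties that depend on the dimension but not on the nonlinearity. For
regularity this has been achieved. Cabr\'e \cite{C} obtained an $L^\infty$
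estimate for every $f$ when $n\le4$. The optimal range $n\le9$ was reached by
Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} for $f\ge0$, and by Huang,
Zhou, and Zou \cite{HZZ} for $f$ of any sign. The global counterpart is the
classification of bounded entire solutions. When $f\ge0$, the stable ones are
constant for $n\le10$ (Dupaigne and Farina \cite{DF}). When $f$ changes sign,
transition layers appear and the expected conclusion is one-dimensional
symmetry. For arbitrary $f$, this conclusion has not been available beyond
dimension three.

Our main result holds in all dimensions.

\begin{theorem}\label{Thm1}
Let $f$ be any $C^1$ function and let $n\ge2$. Every bounded minimizer which
is flat at infinity is one-dimensional.
\end{theorem}

No rate of convergence is assumed in \eqref{flatinf}, and nothing is assumed
about the zeros of $f$. The potential $W$ may vanish to infinite order at $a$
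and $b$, and it may have infinitely many local minima.

The principal application is to the conjecture of De Giorgi \cite{DG}. We write
$x=(x',x_n)$ and, if $\partial_nu>0$,
$$
\underline u(x')=\lim_{x_n\to-\infty}u(x',x_n),\qquad
\overline u(x')=\lim_{x_n\to+\infty}u(x',x_n).
$$

\begin{theorem}\label{Thm2}
Let $f$ be any $C^1$ function and let $u$ be a bounded solution of
\eqref{problem}. Then $u$ is one-dimensional in each of the following cases.

{\rm (i)} $n\le7$ and $u$ is a minimizer.

{\rm (ii)} $n\le8$, $\partial_nu>0$ in $\R^n$, and $\underline u$ and
$\overline u$ are constant.
\end{theorem}

Neither range can be enlarged. For the Allen--Cahn nonlinearity $f(u)=u-u^3$,
Liu, Wang, and Wei \cite{LWW} found minimizers which are not one-dimensional
when $n\ge8$. Del Pino, Kowalczyk, and Wei \cite{DKW} found monotone
counterexamples with limits $\pm1$ when $n\ge9$.

De Giorgi's conjecture was proved by Ghoussoub and Gui \cite{GG} for $n=2$ and
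by Ambrosio and Cabr\'e \cite{AC} for $n=3$. Alberti, Ambrosio, and Cabr\'e
\cite{AAC} showed that for $n\le3$ it holds for every $f\in C^1$. Their method
also covers minimizers in these dimensions. It needs the energy in $B_R$ to
grow essentially no faster than $R^2$, which a planar layer already violates
when $n\ge4$.

The closest earlier work is that of Savin \cite{S}. He proved
Theorems~\ref{Thm1} and~\ref{Thm2} for double-well potentials with $W''>0$ at
the wells. A second proof was given by Wang \cite{W}, and a version for the
$p$-Laplacian by Valdinoci, Sciunzi, and Savin \cite{VSS}. All of these
prescribe the behavior of $W$ at its minima. For degenerate wells, even the
density estimates of Caffarelli and C\'ordoba \cite{CC} are delicate; see
\cite{DFV,SZ} for wells of power type. We know of no previous symmetry result
in the optimal dimensions which is free of hypotheses on $W$.

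For the Allen--Cahn equation itself, recent preprints go beyond minimizers.
They classify the stable solutions in $\R^3$ \cite{CFFFS,LLW} and in $\R^7$
\cite{O}. They do not treat arbitrary nonlinearities, and we make no use of
them.

\begin{remark}\label{rem-min}
{\rm
Monotonicity and minimality are related as follows. If $\partial_nu>0$, the
vertical translates of $u$ foliate the region between $\underline u$ and
$\overline u$. As shown in \cite{AAC}, it follows that $u$ minimizes the energy
in every ball among the competitors $v$ with
$\underline u\le v\le\overline u$. In case (ii) of Theorem~\ref{Thm2} we have
$\underline u\equiv a$ and $\overline u\equiv b$, so $u$ is a minimizer in our
sense. This is the reason for restricting the values of the competitors.
}
\end{remark}

The next result weakens the assumption on the limits, and gives a criterion
with no restriction on the dimension.

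\begin{theorem}\label{Thm3}
Let $f$ be any $C^1$ function and let $u$ be a bounded solution of
\eqref{problem}.

{\rm (i)} Assume that $\partial_nu>0$ and that each of $\underline u$,
$\overline u$ is one-dimensional. Then $u$ is a minimizer. If $n\le8$, then
$u$ is one-dimensional.

{\rm (ii)} Let $n\ge2$ be arbitrary. If $u$ is a minimizer and $\{u=t\}$ is
contained in a half-space for some $t\in(a,b)$, then $u$ is one-dimensional.
\end{theorem}

For the Allen--Cahn equation, (i) is due to Farina and Valdinoci \cite{FV2},
and Lee \cite{L} has proved (ii) without the minimality assumption. The limits
$\underline u$, $\overline u$ are always stable. Hence (i) shows that, for each
given $f$ and each $n\le8$, the full conjecture of De Giorgi in $\R^n$ follows
from the one-dimensional symmetry of bounded stable solutions in $\R^{n-1}$.
This symmetry was conjectured for general $f$ by Dancer \cite{D}. We do not
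prove it here.

We now describe the proof. Let $g$ be the increasing solution of
$g''=W'(g)$ which connects $a$ to $b$, and let $w=(g')^2$. If $W$ has local
minima of very small height close to $b$, the graph of $g$ contains
infinitely many weak layers separated by long plateaus. At a given scale, the
remote layers of $u$ need not follow the main one. Thus one cannot hope to
propagate flatness from one scale to the next for all level sets at once.

We therefore build the relevant range of levels into the definition of
flatness. We compare $u$ with profiles $G$ for which $2W(G)-(G')^2$ equals a
small ``pressure'' $\kappa p$ instead of zero. Such a profile stops at the
first plateau where the pressure cannot be sustained. At scale $R$ and
flatness $\eps$ we take $\kappa=\eps/R$, and on the tail we choose
$$
p(t)=1+\Big(\int_t^\infty w\Big)^{1/2}.
$$
This function is bounded, so the neglected layers exert only a bounded force
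on the rescaled interface. On the other hand $-p'/w\to\infty$, and this forces
curved barriers to touch $u$ at bounded levels. Both properties follow from
the integrability of $w$, which is automatic.

The general scheme (improvement of flatness, sliding of modified profiles, and
a measure estimate for contact points) is Savin's \cite{S}. The variable
$g^{-1}(u)$ is used in \cite{CGS,W}. We replace the density estimates by
Modica's monotonicity formula. We replace Savin's Harnack inequality by a
classical calibration identity, combined with the half-relaxed limits of
Barles and Perthame \cite{BP}. The same argument works when the height $\eps R$
is large and when it is small, so the iteration gives the symmetry directly.

Section~2 contains the improvement of flatness. The three theorems are deduced
from it in Section~3.

\section{Proof of the main estimate}

We start from the gradient bound and the monotonicity formula of Modica. For
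the version below, in which $W$ is nonnegative only on $[a,b]$, see also
\cite{AAC,FV1}.

\begin{theorem}[\textbf{Modica \cite{M1,M3}}]\label{ThmM}
Every bounded solution of \eqref{problem} satisfies
\begin{equation}\label{modica}
|\nabla u|^2\le2W(u)\qquad\text{in }\R^n .
\end{equation}
Moreover, $\rho^{1-n}E(u;B_\rho(x))$ is nondecreasing in $\rho$ for every $x$.
\end{theorem}

Suppose that $u$ is not constant. Then
\begin{equation}\label{Wpos}
W>0\ \text{ in }(a,b),\qquad\text{and hence}\qquad\min\{W(a),W(b)\}=0 .
\end{equation}
Indeed, if $W(t_0)=0$ with $a<t_0<b$, then $W(t)\le C(t-t_0)^2$, so
$|\nabla u|\le C|u-t_0|$. Since $u$ takes the value $t_0$, Gronwall's lemma
would give $u\equiv t_0$.

\begin{lemma}\label{lem-clear}
Let $u$ be a nonconstant minimizer. Then $W(a)=W(b)=0$. For
$t_0\in\{a,b\}$, $x\in\R^n$, and $\rho\ge2$, we have
$E(u;B_\rho(x))\le C\rho^{n-1}$ and
\begin{equation}\label{clear}
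E(u;B_1(x))\le\frac{C}{\rho^n}\int_{B_{2\rho}(x)}|u-t_0|\ dy+\frac C\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_0\in\{a,b\}$ satisfy $W(t_0)=0$. For $r\ge2$, compare $u$ with
$t_0+\xi(u-t_0)$, where $\xi$ is a radial cutoff equal to $0$ in $B_{r-1}(x)$
and to $1$ outside $B_r(x)$. Since $W(t)\le C|t-t_0|$, we get
$$
E(u;B_r(x))\le C\int_{B_r(x)\setminus B_{r-1}(x)}|\nabla u|^2+|u-t_0|\ dy
\le Cr^{n-1}.
$$
Average the first inequality over $r\in(\rho,2\rho)$ and use the second one
with $r=2\rho$. This bounds $\rho^{1-n}E(u;B_\rho(x))$ by the right hand side
of \eqref{clear}, and the monotonicity formula gives \eqref{clear}.

If $W$ were positive at the other endpoint, the energy bound and \eqref{Wpos}
would give $\rho^{-n}\int_{B_{2\rho}(x)}|u-t_0|\to0$ as $\rho\to\infty$. By
\eqref{clear}, $u$ would be constant. Hence $W(a)=W(b)=0$.
\end{proof}

For the rest of this section, $u$ is a minimizer which is flat at infinity.
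Constants $C$ and $c$ depend only on $n$, $W$, and $u(0)$.

Test \eqref{problem} with $\xi(x/R_k)$, where $\xi$ is smooth and compactly
supported in one of the two half-spaces in \eqref{flatinf}. In the limit we
find $W'(a)=W'(b)=0$. The extension of $W$ by zero outside $[a,b]$ is thus a
nonnegative $C^{1,1}$ function on $\R$. Consequently $|W'|\le C\sqrt W$, and
$W$ vanishes at least quadratically at $a$ and $b$. As before, \eqref{modica}
gives $a<u<b$. The solution of
$$
g'=\sqrt{2W(g)},\qquad g(0)=u(0),
$$
is a diffeomorphism from $\R$ onto $(a,b)$. We set
$$
z=g^{-1}(u),\qquad w=(g')^2,\qquad q=\frac{g''}{g'}=\frac{w'}{2w},\qquad
\tau(t)=\int_t^\infty w .
$$
The function $q$ is bounded and of class $C^1$. The function $w$ is positive,
integrable, and tends to zero at $\pm\infty$. In terms of $z$, equations
\eqref{problem} and \eqref{modica} read
\begin{equation}\label{eqz}
\Delta z=q(z)\,(1-|\nabla z|^2),\qquad|\nabla z|\le1,\qquad z(0)=0 .
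\end{equation}
The function $m=1-|\nabla z|^2\ge0$ belongs to $W^{2,s}_{\rm loc}$ for all
$s<\infty$ and satisfies
$$
\Delta m+2q(z)\nabla z\cdot\nabla m+2q'(z)|\nabla z|^2m=-2|D^2z|^2 .
$$
By the strong maximum principle, either $m>0$ everywhere, or $m\equiv0$ and $z$
is affine (this observation is from \cite{CGS}). In the second case $u$ is
one-dimensional. We therefore assume from now on that
\begin{equation}\label{strict}
|\nabla z|<1\qquad\text{in }\R^n .
\end{equation}

Next we define the barriers. Fix a nonnegative $p\in C^1(\R)$ with
$$
p=0\ \text{ in }(-\infty,0],\qquad p=1+\sqrt\tau\ \text{ in }[1,\infty).
$$
For $\kappa>0$, let $L_\kappa$ be the first positive zero of $w-\kappa p$. Then
$L_\kappa\to\infty$ as $\kappa\to0$. For $t\le L_\kappa$ put
$$
s_\kappa(t)=\Big(1-\frac{\kappa p(t)}{w(t)}\Big)^{1/2},\qquad
\Theta_\kappa(t)=\int_0^t\frac{dt'}{s_\kappa(t')},
$$
and put $\Theta_\kappa(t)=+\infty$ for $t>L_\kappa$. The function
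$\Theta_\kappa$ is lower semicontinuous, is nondecreasing both in $t$ and in
$\kappa$, and equals $t$ for $t\le0$. For every $\ell>0$ and all sufficiently
small $\kappa$,
\begin{equation}\label{near}
\Theta_\kappa(t)\ge t\ \text{ for all }t,\qquad
\Theta_\kappa(t)\le t+C_\ell\,\kappa\ \text{ for }t\le\ell .
\end{equation}
We denote by $\theta_\kappa$ the inverse of $\Theta_\kappa$, continued by the
constant $L_\kappa$ if $\Theta_\kappa(L_\kappa)<\infty$. It satisfies
$\theta_\kappa'=s_\kappa(\theta_\kappa)$ on all of $\R$, and
$\Theta_\kappa(z)\ge t$ implies $z\ge\theta_\kappa(t)$.

\begin{lemma}\label{lem-contact}
Let $\kappa$ be small, and let $d$ be a $C^2$ function with
$|\nabla d|\equiv1$ near a point $x$. Suppose that $d-\Theta_\kappa(z)$ is
finite at $x$ and has a local maximum there. Then $z(x)>0$ and
$\Delta d(x)\le C_0\kappa$. If $z(x)\ge1$, then
$$
\Delta d(x)\le-\frac{\kappa}{4\sqrt{\tau(z(x))}} .
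$$
\end{lemma}

\begin{proof}
Write $L$, $s$, $\Theta$ without the index. At a point where $z\le0$, the
derivative of $d-\Theta(z)$ in the direction $\nabla d$ is
$1-\nabla z\cdot\nabla d$, which is positive by \eqref{strict}. Hence
$0<z(x)\le L$.

Suppose that $z(x)=L$. We claim that, along some segment issuing from $x$, we
have $z<L$ and $d(x)-d\le C(L-z)$. If $\nabla z(x)\ne0$, take the direction
$-\nabla z(x)$. If $\nabla z(x)=0$, then $\Delta z(x)=q(L)<0$, because
$w'(L)\le\kappa p'(L)<0$. In this case take a direction $\xi$ with
$\partial_{\xi\xi}z(x)<0$ and $\xi\cdot\nabla d(x)\ge0$. Since
$\Theta'(t)\to\infty$ as $t\uparrow L$, the claim contradicts the maximality
of $x$.

Thus $0<z(x)<L$. At $x$ we have $|\nabla z|=s$ and, by \eqref{eqz},
$$
\Delta d\le\Theta'\Delta z+\Theta''|\nabla z|^2=\frac{q\,(1-s^2)}{s}-s' .
$$
Multiplying by $2ws$ we obtain
$$
2ws\,\Delta d\le\big(w(1-s^2)\big)'=\kappa p' .
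$$
If $z(x)\ge1$, we conclude using $p'=-w/(2\sqrt\tau)$ and $s\le1$. If
$z(x)<1$, we conclude using $s\ge1/2$, with $C_0=\max_{[0,1]}|p'|/w$.
\end{proof}

The function $-u(-x)$ is a minimizer for the potential $W(-t)$, and its
profile variable is $-z(-x)$. Let $\widetilde\Theta_\kappa$ be the function
constructed as above for this reflected problem, and put
$\Theta^-_\kappa(t)=-\widetilde\Theta_\kappa(-t)\le t$. Every statement about
$\Theta_\kappa$ has a reflected version for $\Theta_\kappa^-$, which we use
without further comment.

We say that $u$ is {\it $\eps$-flat in $B_R$} if there is a unit vector $e$
such that, with $\eta=\eps R$ and $\kappa=\eps/R$,
\begin{equation}\label{flat}
x\cdot e-\Theta_\kappa(z)\le\eta\quad\text{and}\quad
x\cdot e-\Theta^-_\kappa(z)\ge-\eta\qquad\text{in }B_R .
\end{equation}
The main estimate is the following.

\begin{proposition}\label{prop-main}
There exist $\lambda\in(0,1/4]$, $\eps_0\in(0,1)$, and $R_0\geq1$ with the
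following property. If $0<\eps\le\eps_0$, $R\ge R_0$, and $u$ is $\eps$-flat in
$B_R$, then $u$ is $\eps/2$-flat in $B_{\lambda R}$.
\end{proposition}

\begin{proof}
The number $\lambda$ will be fixed in Step 6. If no $\eps_0$ and $R_0$ work,
there are sequences $\eps_j\to0$ and $R_j\to\infty$ for which the hypothesis
holds and the conclusion fails. After a rotation depending on $j$, we may
assume that $e=e_n$. We mostly omit the index $j$, which is always taken
large, and $o(\cdot)$ refers to $j\to\infty$. Note that
$$
\kappa=o(\eta),\qquad\eps=o(\eta),\qquad\eta=o(R),\qquad\kappa\eta=\eps^2,
$$
while $\eta$ itself may tend to $0$ or to $\infty$. Balls in $\R^{n-1}$ are
denoted by $B'$, and we put $Z=B'_{R/2}\times[-R/4,R/4]$.

By \eqref{near} and \eqref{flat}, in $B_R$ we have
\begin{equation}\label{rough}
\begin{split}
z&\ge x_n-\eta-C\kappa\quad\text{where }z\le3,\\
z&\le x_n+\eta+C\kappa\quad\text{where }z\ge-3 .
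\end{split}
\end{equation}
In particular, $z(x',R/4)>3$ and $z(x',-R/4)<-3$ for $|x'|\le3R/4$.

\smallskip

\underline{\it Step 1}. {\it Doubling the pressure creates room at the top.}
Write $\theta=\theta_{2\kappa}$ and define
$$
\Lambda(t)=t-\Theta_\kappa(\theta(t)).
$$
This is finite because $L_{2\kappa}<L_\kappa$, and it vanishes for $t\le0$.
With all functions on the right evaluated at $\theta(t)$,
\begin{equation}\label{Lam}
\Lambda'(t)=1-\frac{s_{2\kappa}}{s_\kappa}
\ge\frac{s_\kappa^2-s_{2\kappa}^2}{2}=\frac{\kappa p}{2w} .
\end{equation}
The derivative of $g\circ\theta$ is $(w-2\kappa p)^{1/2}$, and its integral is
at most $b-a$. Hence $w-2\kappa p\le C/R^2$ for $t$ in at least half of the
interval $(2,R/8)$. For these $t$ we have $\theta(t)\ge1$, so $p\ge1$ and
$\kappa p/w\ge\eta/(2\eta+C)$. Therefore
$$
\frac{\Lambda(R/8)}{\eta}\ge\frac{cR}{1+\eta}\longrightarrow\infty .
$$

Let $|x'|\le3R/4$ and $x_n=R/4$, and suppose that $t=\Theta_{2\kappa}(z(x))$ is
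finite. Then $z(x)=\theta(t)$ and $t\ge x_n-\eta\ge R/8$. Thus
$t=\Theta_\kappa(z(x))+\Lambda(t)\ge x_n-\eta+\Lambda(R/8)$. We conclude that
\begin{equation}\label{top}
\frac{x_n-\Theta_{2\kappa}(z)}{\eta}\longrightarrow-\infty
\qquad\text{uniformly on }\overline{B'_{3R/4}}\times\{R/4\}.
\end{equation}

\smallskip

\underline{\it Step 2}. {\it We prove that}
\begin{equation}\label{excess}
\int_{Z\cap\{|z|<3\}}|\nabla z-e_n|^2\ dx\le C\eps^2R^{n-1}.
\end{equation}
Take $\psi(x')$ with $-\eta\le\psi\le2\eta$ and $|\nabla\psi|\le C\eps$, equal
to $2\eta$ in $B'_{R/2}$ and to $-\eta$ on $\partial B'_{3R/4}$. Let $\xi$ be a
smooth nondecreasing function equal to $0$ in $(-\infty,-1]$ and to $1$ in
$[0,\infty)$. For a large number $Y$, put
$$
G(t)=a+\xi(t+Y)\big(g(\theta(t))-a\big),\qquad
\gamma(x)=G\big(x_n+\psi(x')\big).
$$

We have $\gamma\le u$ on the boundary of $B'_{3R/4}\times(-\infty,R/4)$. On the
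top this follows from \eqref{top}. On the lateral boundary it follows from
\eqref{flat} when $|x_n|\le R/4$. When $x_n<-R/4$, the bound $|\nabla z|\le1$
gives $z\ge x_n-\eta$, which suffices. Let $U$ be the subset of this cylinder
where $\gamma>u$. It is bounded, since $\gamma=a$ for $x_n$ very negative. By
\eqref{near} and \eqref{rough}, $\Theta_{2\kappa}(z)<x_n+2\eta$ on
$Z\cap\{|z|<3\}$. Hence $U$ contains this set.

Let $\Phi'=\sqrt{2W}$. For every function $v$ with values in $[a,b]$,
\begin{equation}\label{calib}
\frac12|\nabla v|^2+W(v)=\frac12\big|\nabla v-\Phi'(v)e_n\big|^2+\partial_n\Phi(v).
\end{equation}
The last term has the same integral over $U$ for $v=u$ and for $v=\gamma$,
because $u=\gamma$ on $\partial U$. The minimality of $u$ thus gives
\begin{equation}\label{compare}
\int_Uw(z)|\nabla z-e_n|^2\ dx\le\int_U\big|\nabla\gamma-\Phi'(\gamma)e_n\big|^2\ dx .
\end{equation}

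Write $t=x_n+\psi(x')$. The contribution of $\{-Y-1<t<-Y\}$ to the right hand
side tends to zero as $Y\to\infty$. For $t\ge-Y$ the integrand is
$$
w\,s_{2\kappa}^2\,|\nabla\psi|^2+w\,(1-s_{2\kappa})^2,
$$
with $w$ and $s_{2\kappa}$ evaluated at $\theta(t)$. Since
$\theta'=s_{2\kappa}\le1$, the integral of the first term along a vertical
line is at most $C\eps^2\int_\R w$. The second term vanishes for $t\le0$, and
by \eqref{Lam} it satisfies
$$
w(1-s_{2\kappa})^2\le w(1-s^2_{2\kappa})^2=\frac{4\kappa^2p^2}{w}\le C\kappa\,\Lambda'(t).
$$
A point of $U$ with $t>0$ lies in $B_R$ and satisfies $z<\theta(t)$. Therefore
$$
t-\Lambda(t)\ge\Theta_\kappa(z)\ge x_n-\eta\ge t-3\eta ,
$$
that is, $\Lambda(t)\le3\eta$. As $\Lambda$ is nondecreasing, the second term
contributes at most $C\kappa\eta=C\eps^2$ on each vertical line of $U$. Now
\eqref{excess} follows from \eqref{compare}, since $w\ge c$ on $[-3,3]$.

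\smallskip

\underline{\it Step 3}. {\it The height of the interface.}
For $x'\in B'_{R/2}$ let
$$
J(x')=\{x_n\in(-R/4,R/4):|z|<3\},\qquad
I(x')=\int_{J(x')}|\nabla z-e_n|^2\ dx_n .
$$
Since $\int_J\partial_nz\,dx_n=6$, we have $|J|\le6+(|J|\,I)^{1/2}$, and so
\begin{equation}\label{J}
|J|\le12+I .
\end{equation}
Let $S(t)=\min\{1,\max\{0,t+1/2\}\}$, and define
$$
H_j(y)=\frac1\eta\int_{-R/4}^{R/4}\chi_{\{x_n>0\}}-S\big(z(Ry,x_n)\big)\ dx_n,
\qquad y\in B'_{1/2}.
$$
If $z$ were equal to $x_n-h$, we would have $\eta H_j=h$. Hence \eqref{rough}
gives $|H_j|\le2$. By \eqref{excess}, \eqref{J}, and Cauchy--Schwarz,
$$
\int_{B'_{1/2}}|\nabla H_j|\ dy\le\frac{R^{1-n}}{\eps}
\int_{Z\cap\{|z|<3\}}|\nabla z-e_n|\ dx\le C .
$$
After passing to a subsequence, $H_j\to H$ in $L^1(B'_{1/2})$.

Put $\beta=(\eps\min\{1,\eta\})^{1/2}$, so that $\eps=o(\beta)$ and
$\beta=o(\min\{1,\eta\})$. We call $x'$ {\it good} if $I(x')\le\beta^2$. By
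\eqref{excess}, the remaining $x'$ form a set of measure $o(R^{n-1})$. Using
\eqref{J} we deduce that
\begin{equation}\label{bad}
\big|\{x\in Z:|z(x)|<3,\ x'\text{ is not good}\}\big|=o(R^{n-1}).
\end{equation}

If $x'$ is good, then $|J|\le13$ and $\int_J|1-\partial_nz|\,dx_n\le4\beta<1$.
Along this vertical line, $z$ cannot decrease by $1$ within the range
$[-3,3]$. Hence the smallest interval containing $\{|z|\le2\}$ is contained in
$J$. On this interval $x_n-z$ stays within $4\beta$ of a constant $h$, while
$z<-2$ below it and $z>2$ above it. It follows that
$S(x_n-h-4\beta)\le S(z)\le S(x_n-h+4\beta)$ on the whole line. Consequently,
\begin{equation}\label{good}
\big|x_n-z-\eta H_j(x'/R)\big|\le8\beta=o(\eta)
\qquad\text{if $x'$ is good and }|z|\le2 .
\end{equation}

\smallskip

\underline{\it Step 4}. {\it The relaxed limits.}
For $y\in B'_{1/2}$ define
$$
\oH(y)=\limsup_{\substack{j\to\infty,\ x\in Z\\ x'/R\to y}}
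\frac{x_n-\Theta_{2\kappa}(z(x))}{\eta},\qquad
\uH(y)=\liminf_{\substack{j\to\infty,\ x\in Z\\ x'/R\to y}}
\frac{x_n-\Theta^-_{2\kappa}(z(x))}{\eta}.
$$
These functions are upper and lower semicontinuous, respectively. The two
quotients agree where $z=0$, and $z$ has a zero on each vertical segment of
$Z$. Together with \eqref{flat} and $z(0)=0$, this gives
\begin{equation}\label{order}
-1\le\uH\le\oH\le1,\qquad\uH(0)\le0\le\oH(0).
\end{equation}

Let $Q$ be a quadratic polynomial in $\R^{n-1}$. We say that a sequence of
smooth functions $d$ on $B_R$ is {\it adapted to $Q$} if $|\nabla d|=1$,
$\partial_nd>0$, and
$$
d=x_n-\eta Q(x'/R)+o(\eta),\qquad\Delta d=-\kappa\Delta Q+o(\kappa),
$$
uniformly in $B_R$. The signed distance to the graph $x_n=\eta Q(x'/R)$ is
adapted to $Q$. Indeed, this graph has slope $O(\eps)$ over $B'_{2R}$ and
curvatures $O(\kappa)$, while $\eps^2R=o(\eta)$ and $\kappa R\to0$.

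Let $\overline{B'_r}(y_0)\subset B'_{1/2}$, let $A\ge2$ be fixed, and let $d$ be
adapted to $Q$. Consider the upper semicontinuous function
$$
\Psi=d-\Theta_{A\kappa}(z)\qquad\text{on}\qquad
Z_r=\overline{B'_{rR}}(Ry_0)\times[-R/4,R/4].
$$
Suppose that, along a subsequence,
\begin{equation}\label{inside}
\liminf\ \frac1\eta\max_{Z_r}\Psi>\max_{\partial B'_r(y_0)}(\oH-Q).
\end{equation}
Then the maximum of $\Psi$ is attained at an interior point of $Z_r$. In fact,
$\Theta_{A\kappa}\ge\Theta_{2\kappa}$, so the lateral boundary is excluded by
\eqref{inside} and the top by \eqref{top}. On the bottom we have $z<0$, and
$\Psi$ increases in the inward direction $\nabla d$ by \eqref{strict}. Thus
Lemma~\ref{lem-contact} applies at the maximum point, with $A\kappa$ in place
of $\kappa$.

If $\oH-Q$ has a strict local maximum at $y_0$, then \eqref{inside} holds with
$A=2$ and $r$ small. The lemma gives $\Delta Q\ge-2C_0$. The same argument
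applies to the reflected problem. Hence, in the viscosity sense,
\begin{equation}\label{visc}
\Delta\oH\ge-C,\qquad\Delta\uH\le C\qquad\text{in }B'_{1/2}.
\end{equation}

\smallskip

\underline{\it Step 5}. {\it We prove that $\oH=H=\uH$ almost everywhere.}
Fix $y_0\in B'_{1/2}$ and $\mu>0$. Let $r$ be so small that
$\overline{B'_r}(y_0)\subset B'_{1/2}$, that $\oH\le\oH(y_0)+\mu$ in this ball,
and that $M:=8\mu/r^2\ge1$. We will show that
\begin{equation}\label{measure}
\big|\{y\in B'_r(y_0):H(y)\ge\oH(y_0)-\mu\}\big|\ge c\,r^{n-1},
\end{equation}
with $c>0$ independent of $\mu$ and $r$. We work along a subsequence which
realizes the upper limit defining $\oH(y_0)$.

We first check that this upper limit is nearly realized at bounded levels.
Apply Step 4 in $Z_{r/8}$ with $A=2$ and $Q=M_1|y-y_0|^2$, where $M_1$ is so
large that \eqref{inside} holds. At the maximum point $\bar x$ we have
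$\Delta d\ge-2nM_1\kappa$. By Lemma~\ref{lem-contact}, and since
$\tau(t)\to0$ as $t\to\infty$, the value $z(\bar x)$ is bounded independently
of $j$. As $Q\ge0$, we also have
$\bar x_n-z(\bar x)\ge\eta(\oH(y_0)-o(1))$. By \eqref{near}, for every fixed $A$,
\begin{equation}\label{xbar}
\bar x\in Z_{r/8},\qquad
\bar x_n-\Theta_{A\kappa}(z(\bar x))\ge\eta\big(\oH(y_0)-o(1)\big).
\end{equation}

Now take $A=2+5nM\sqrt{\tau(1)}\le CM$ and $\varrho=1/(M\kappa)$. For
$\zeta\in B'_{r/8}(y_0)$ consider
$$
d_\zeta(x)=\varrho-|x-(R\zeta,\varrho)|,\qquad
\Psi_\zeta=d_\zeta-\Theta_{A\kappa}(z).
$$
The function $d_\zeta$ is adapted to $Q_\zeta=\frac M2|y-\zeta|^2$, uniformly in
$\zeta$. We have $Q_\zeta\le\mu/4$ in $\overline{B'_{r/8}}(y_0)$ and
$Q_\zeta\ge9\mu/4$ outside $B'_{7r/8}(y_0)$. By \eqref{xbar} and Step 4,
$\Psi_\zeta$ attains its maximum over $Z_r$ at an interior point $x^\zeta$, and
\begin{equation}\label{high}
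x^\zeta\in Z_{7r/8},\qquad
x^\zeta_n-z(x^\zeta)\ge\eta\big(\oH(y_0)-\mu/2\big).
\end{equation}
Since $\Delta d_\zeta\ge-nM\kappa$, Lemma~\ref{lem-contact} and the choice of
$A$ give $0<z(x^\zeta)<1$. By \eqref{rough}, $B_8(x^\zeta)\subset Z_r$.

Let $\nu^\zeta=\nabla d_\zeta(x^\zeta)$ and
$v=z-z(x^\zeta)-\nu^\zeta\cdot(x-x^\zeta)$. The maximality of $x^\zeta$,
\eqref{near}, and $|D^2d_\zeta|\le CM\kappa$ give
$$
v\ge-CM\kappa\ \text{ in }B_8(x^\zeta),\qquad v(x^\zeta)=0 .
$$
Since $|\nu^\zeta|=1$, equation \eqref{eqz} can be written as
$$
\Delta v+q(z)\,(\nabla z+\nu^\zeta)\cdot\nabla v=0 .
$$
The drift is bounded by $2\sup|q|$. The Harnack inequality and the interior
gradient estimate yield
\begin{equation}\label{tilt}
|\nabla z-\nu^\zeta|\le CM\kappa\qquad\text{in }B_2(x^\zeta).
\end{equation}

The parameter $\zeta$ can be recovered from $x=x^\zeta$ and $\nu=\nu^\zeta$ by
$$
R\zeta=x'+(\varrho-x_n)\,\nu'/\nu_n ,
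$$
and $|\nu-e_n|\le CM\eps$. If $|x^{\zeta_1}-x^{\zeta_2}|<2$, then \eqref{tilt}
gives $|\nu^{\zeta_1}-\nu^{\zeta_2}|\le C/\varrho$, and therefore
$R|\zeta_1-\zeta_2|\le C$. Choose a maximal family of points $x^\zeta$ with
mutual distances at least $2$. The balls of radius $C/R$ centered at the
corresponding parameters cover $B'_{r/8}(y_0)$. Hence the family has at least
$c(rR)^{n-1}$ elements.

The unit balls centered at these points are disjoint. In each of them
$|z|<2$, and $|\nabla z-e_n|\le CM\eps=o(\eta)$ by \eqref{tilt}. In view of
\eqref{high}, the inequality $x_n-z\ge\eta(\oH(y_0)-3\mu/4)$ holds in their
union, whose volume is at least $c(rR)^{n-1}$. By \eqref{bad}, at least half of
this volume lies over good points. Each good vertical line meets the union in
length at most $13$. By \eqref{good}, $H_j\ge\oH(y_0)-\mu$ on a subset of
$B'_r(y_0)$ of measure at least $cr^{n-1}$. Since $H_j\to H$ in $L^1$, this
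proves \eqref{measure}.

If $y_0$ is a Lebesgue point of $H$, we let $r\to0$ and then $\mu\to0$ in
\eqref{measure}, and obtain $H(y_0)\ge\oH(y_0)$. By reflection,
$H(y_0)\le\uH(y_0)$. Together with \eqref{order}, this completes Step 5.

\smallskip

\underline{\it Step 6}. {\it Conclusion.}
By \eqref{visc}, the functions $\oH+C|y|^2$ and $-\uH+C|y|^2$ are subharmonic.
In particular, \eqref{visc} holds in the sense of distributions, and the value
of $\oH$ or $\uH$ at any point is the limit of its averages over small balls.
Step 5 now shows that $\oH=\uH$ everywhere. Calling this function $H$, we have
$|H|\le1$, $|\Delta H|\le C$, and $H(0)=0$. By interior estimates for the
Poisson equation, there is $\omega\in\R^{n-1}$ such that
$$
|\omega|\le C_1,\qquad|H(y)-\omega\cdot y|\le C_1|y|^{3/2}\quad\text{for }|y|\le1/4 .
$$
The constant $C_1$ does not depend on the sequences $\eps_j$ and $R_j$. We fix
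$\lambda\in(0,1/4]$ with $C_1\lambda^{1/2}\le1/4$.

Let $e'$ be the unit vector in the direction of $(-\eps\omega,1)$. In
$B_{\lambda R}$ we have $x_n-\eta\,\omega\cdot x'/R=x\cdot e'+o(\eta)$. By the
definition of $\oH$ and $\uH$,
$$
x\cdot e'-\Theta_{2\kappa}(z)\le\frac{\lambda\eta}{2}\quad\text{and}\quad
x\cdot e'-\Theta^-_{2\kappa}(z)\ge-\frac{\lambda\eta}{2}\qquad\text{in }B_{\lambda R}.
$$
The flatness $\eps/2$ and the radius $\lambda R$ correspond to the height
$\lambda\eta/2$ and to the pressure $\kappa/(2\lambda)\ge2\kappa$. Increasing
the pressure preserves both inequalities. Hence $u$ is $\eps/2$-flat in
$B_{\lambda R}$, contrary to the choice of the sequences.
\end{proof}

\section{Proof of Theorems \ref{Thm1}, \ref{Thm2}, and \ref{Thm3}}

To start the iteration we must pass from the $L^1$ convergence
\eqref{flatinf} to the pointwise condition \eqref{flat}. The latter involves
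all levels up to $L_\kappa$, and $L_\kappa\to\infty$. We keep the notation of
Section~2.

\begin{proposition}\label{prop-start}
Let $u$ be a minimizer which satisfies \eqref{flatinf}, and let
$\eps\in(0,1)$. Then $u$ is $\eps$-flat in $B_{R_k}$ for all large $k$.
\end{proposition}

\begin{proof}
By reflection, it suffices to prove the first inequality in \eqref{flat}. Write
$R=R_k$, $\kappa=\eps/R$, and $\rho=\eps R/4$. Fix $\ell\ge1$ with
$8n\tau(\ell)<\eps^2$, and let
$$
V=B_{3R}\cap\{x\cdot e>\eps R/2\}.
$$
By \eqref{flatinf} and \eqref{clear}, $E(u;B_1(x))\to0$ uniformly for $x\in V$.
Since $\nabla u$ is bounded, $W(u)\to0$ uniformly in $V$. As $V$ is connected,
\eqref{Wpos} and \eqref{flatinf} show that $u\to b$ uniformly in $V$. In
particular, $u>g(\ell)$ in $V$ and $L_\kappa>\ell$ for large $k$.

Consider the minimizers of $E(\cdot\,;B_\rho)$ among $H^1$ functions with
values in $[g(\ell),b]$ and boundary value $g(\ell)$. They form a nonempty
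compact set in $L^1$. Let $v$ be one of them with the least integral.
Comparison with $g(\ell+\rho-|x|)$ gives
$$
E(v;B_\rho)\le n|B_1|\,\tau(\ell)\,\rho^{n-1}
<\frac{\eps^2}{8}|B_1|\,\rho^{n-1}=\frac\kappa2|B_\rho| .
$$
On the other hand, $W\ge\kappa/2$ on $[g(\ell),g(L_\kappa)]$. Hence $v$ has a
Lebesgue point $x_*\in B_\rho$ with $v(x_*)>g(L_\kappa)$.

Let $\overline{B_\rho}(x_0)\subset V$ and $u_0=u(x_0+\cdot)$. In $B_\rho$ we have
$$
E(\min\{u_0,v\})+E(\max\{u_0,v\})=E(u_0)+E(v),
$$
and $E(\max\{u_0,v\})\ge E(u_0)$ because $u$ is a minimizer. Thus
$\min\{u_0,v\}$ solves the same minimization problem as $v$. By the choice of
$v$, we get $v\le u_0$ almost everywhere, and so $u(x_0+x_*)>g(L_\kappa)$.
Varying $x_0$, we conclude that
$$
z>L_\kappa\qquad\text{in }B_{2R}\cap\{x\cdot e\ge\eps R\}.
$$
On this set $\Theta_\kappa(z)=+\infty$. At the remaining points of $B_R$, the
bound $|\nabla z|\le1$ gives $\Theta_\kappa(z)\ge z\ge x\cdot e-\eps R$.
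\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Suppose that $u$ is not one-dimensional, so that \eqref{strict} holds. By
Proposition~\ref{prop-start}, $u$ is $\eps_0$-flat in $B_{R_k}$ for large $k$.
Let $j_k$ be the largest integer such that $r_k:=\lambda^{j_k}R_k\ge R_0$.
Applying Proposition~\ref{prop-main} $j_k$ times, we find that $u$ is
$2^{-j_k}\eps_0$-flat in $B_{r_k}$. Here $R_0\le r_k<R_0/\lambda$ and
$j_k\to\infty$. Hence both $\eta$ and $\kappa$ tend to zero in \eqref{flat}. By
\eqref{near}, along a subsequence we obtain $z=x\cdot e$ in $B_{R_0}$ for some
unit vector $e$. This contradicts \eqref{strict}.
\end{proof}

To verify flatness at infinity we need two classical results. The first is the
convergence of minimizers to minimal boundaries; see Modica \cite{M2}. It
requires only that $W$ be positive in $(a,b)$ and zero at $a$ and $b$, with no
nondegeneracy. The boundary values of a competitor are adjusted on an annulus
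of unit width, as in the proof of Lemma~\ref{lem-clear}.

\begin{proposition}[\cite{M2}]\label{prop-gamma}
Let $u$ be a minimizer, and assume that $W>0$ in $(a,b)$ and $W(a)=W(b)=0$.
Then there are $R_k\to\infty$ and a set $K\subset\R^n$ of locally minimal
perimeter such that $u(R_kx)\to a+(b-a)\chi_K$ in $L^1_{\rm loc}(\R^n)$.
\end{proposition}

The second is the Bernstein theorem of De Giorgi, Almgren, and Simons, together
with the half-space theorem for minimal boundaries. See Chapter~17 of \cite{G};
case (b) is the form used in \cite{S}.

\begin{proposition}[\cite{Si,G}]\label{prop-bern}
Let $K\subset\R^n$ have locally minimal perimeter, and assume that both $K$ and
its complement have positive measure. Then, up to a null set, $K$ is a
half-space in each of the following cases:

{\rm (a)} $n\le7$;

{\rm (b)} $n=8$ and $K+te_n\subset K$ for all $t>0$;

{\rm (c)} $K$ or its complement contains a half-space.
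\end{proposition}

Let $u$ be a nonconstant minimizer. By \eqref{Wpos} and Lemma~\ref{lem-clear},
Proposition~\ref{prop-gamma} applies and provides a set $K$. Both $K$ and its
complement meet every ball $B_\delta$ in positive measure. Otherwise,
\eqref{clear} with $\rho=\delta R_k/4$ would give $E(u;B_1(x))=0$ for every $x$.
Therefore, in each case of Proposition~\ref{prop-bern}, $K$ is a half-space
whose boundary contains the origin. Then $u$ is flat at infinity, and it is
one-dimensional by Theorem~\ref{Thm1}.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Part (i) is case (a) of the preceding discussion. In part (ii), $u$ is a
minimizer by Remark~\ref{rem-min}, and $K+te_n\subset K$ for $t>0$ because
$\partial_nu>0$. We conclude by (a) or (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
In part (ii), $u-t$ has a fixed sign in some half-space. Hence $K$ falls under
case (c).

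In part (i) it suffices to show that $u$ is a minimizer, since the symmetry
then follows as in Theorem~\ref{Thm2}. The limits $\underline u$ and
$\overline u$ are stable solutions, and a bounded stable solution of one
variable is constant or strictly monotone; see \cite{AAC}. In the monotone
case, conservation of energy for the ordinary differential equation shows that
$W$ takes the same value at its two limits. Note also that
$a=\inf\underline u$ and $b=\sup\overline u$.

By \eqref{Wpos} and reflection, we may assume that $W(a)=0$. We claim that
$W(b)=0$ as well. Suppose not. Then $a$ is the only zero of $W$ in $[a,b]$, so
$\underline u\equiv a$ and $\inf W(\overline u)>0$. By Remark~\ref{rem-min}, we
may compare $u$ with $a+\xi(u-a)$ as in Lemma~\ref{lem-clear}. This gives
$E(u;B_\rho(x))\le C\rho^{n-1}$ for all $x$ and all $\rho\ge2$. Letting
$x_n\to\infty$, we get $c\rho^n\le C\rho^{n-1}$ for all $\rho\ge2$, which is
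absurd.

It follows that each of $\underline u$, $\overline u$ is either a constant at
which $W$ vanishes, or a monotone solution of one variable connecting $a$ to
$b$ and satisfying equality in \eqref{modica}. In both cases it minimizes the
energy in every ball among functions with values in $[a,b]$. For a constant
this is clear. For a monotone solution it follows from \eqref{calib}, with
$e_n$ replaced by the direction in which the solution increases.

Now let $v$ be a competitor for $u$ in a ball, with $a\le v\le b$. Since
$E(\max\{v,\overline u\})\ge E(\overline u)$, we have
$E(\min\{v,\overline u\})\le E(v)$. In the same way, truncating from below by
$\underline u$ does not increase the energy. The resulting competitor lies
between $\underline u$ and $\overline u$, so its energy is at least that of $u$
by Remark~\ref{rem-min}. Hence $u$ is a minimizer.
\end{proof}

\end{document}
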